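\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainth}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\oo}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\mt}{\widetilde M}
\newcommand{\wwp}{\widetilde\Phi}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\title[Quasigeodesic singular pseudo-Anosov flows]{Singular pseudo-Anosov flows in hyperbolic $3$-manifolds are quasigeodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a pseudo-Anosov flow in a closed hyperbolic $3$-manifold is quasigeodesic unless it is an $\R$-covered Anosov flow. In particular every such flow with a singular orbit is quasigeodesic. This extends Fenley's theorem on Anosov flows and answers a question of his. We deduce the continuous extension property for foliations almost transverse to these flows. We also show that any pseudo-Anosov flow is quasigeodesic in a hyperbolic complement of closed orbits.
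\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the large scale geometry of pseudo-Anosov flows in closed hyperbolic $3$-manifolds. A flow is \emph{quasigeodesic} if each orbit, lifted to the universal cover and parametrized by arclength, is a quasi-isometric embedding of the line. We determine exactly which pseudo-Anosov flows have this property.

The first examples were the suspension flows studied by Cannon and Thurston \cite{CT}. Fenley and Mosher \cite{FM} added the flows almost transverse to finite depth foliations, and Fenley \cite{Fe4} the flows without perfect fits. There is also an obstruction. A flow is \emph{$\R$-covered} if it has no singular orbits and its stable foliation, lifted to the universal cover, has leaf space $\R$. Many hyperbolic manifolds carry such flows, and they are never quasigeodesic \cite{Fe1}.

In \cite{Fe5} Fenley showed that a pseudo-Anosov flow in a closed hyperbolic manifold is quasigeodesic exactly when its free homotopy classes of closed orbits have bounded size. In \cite{Fe6} he established this bound for Anosov flows that are not $\R$-covered. That proof uses Candel's theorem to make the stable leaves hyperbolic surfaces, which is not possible in the presence of prongs. The first question at the end of \cite{Fe6} is whether flows with singular orbits are always quasigeodesic. In the opposite direction, Frankel and Landry \cite{FL} have since deformed every quasigeodesic flow to a pseudo-Anosov one. As far as we know Fenley's question has stayed open. We answer it:

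\begin{mainth}
Let $\Phi$ be a pseudo-Anosov flow in a closed hyperbolic $3$-manifold. Then $\Phi$ is quasigeodesic if and only if it is not $\R$-covered. In particular, if $\Phi$ has a singular orbit then $\Phi$ is quasigeodesic.
\end{mainth}

The ``only if'' part is the result of \cite{Fe1} just mentioned. Our proof of the ``if'' part does not use the Anosov case, so it also gives a shorter proof of the main theorem of \cite{Fe6}.

\begin{convention}
Pseudo-Anosov flows may be topological, singular orbits have at least three prongs, and Anosov flows are included. In a hyperbolic manifold these flows are transitive \cite{Mo}, hence orbit equivalent to smooth ones \cite{Sh,AT}. Being quasigeodesic and being $\R$-covered are unaffected by orbit equivalences and finite covers. In the proof we therefore take the flow smooth and the manifold oriented.
\end{convention}

The Main Theorem is deduced from the following bound.

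\begin{theorem}\label{bound}
Let $\Phi$ be a pseudo-Anosov flow in a closed hyperbolic $3$-manifold $M$, and suppose that $\Phi$ is not $\R$-covered. There is $N$ so that no nontrivial element of $\pi_1(M)$ preserves more than $N$ orbits of the lifted flow. Hence at most $N$ closed orbits lie in any one free homotopy class.
\end{theorem}

There are several consequences. The first two extend results that \cite{Fe6} obtains from the Anosov case, or remove the quasigeodesic hypothesis from earlier theorems.

\begin{theorem}\label{existence}
If a closed hyperbolic $3$-manifold has a pseudo-Anosov flow, then the manifold or a double cover has a quasigeodesic pseudo-Anosov flow.
\end{theorem}

Together with \cite{FL}, this says that up to a double cover the same closed hyperbolic manifolds carry pseudo-Anosov flows and quasigeodesic flows.

\begin{theorem}\label{extension}
Let $\Phi$ be a pseudo-Anosov flow in a closed hyperbolic $3$-manifold, and suppose that $\Phi$ is not $\R$-covered. Then every foliation almost transverse to $\Phi$ has the continuous extension property. In addition the ideal circle of the orbit space of $\Phi$ maps continuously and equivariantly onto the sphere at infinity.
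\end{theorem}

The $\R$-covered exception disappears once closed orbits are removed.

\begin{theorem}\label{drilled}
Let $\Phi$ be a smooth pseudo-Anosov flow in any closed orientable $3$-manifold. Take a nonempty finite set of closed orbits with hyperbolic complement, and let $V$ be the compact manifold obtained by blowing these orbits up to boundary tori. Then the induced flow in $V$ is uniformly quasigeodesic for any Riemannian metric on $V$.
\end{theorem}

\subsection{Ideas in the proof of the Main Theorem}

Large free homotopy classes produce long strings of lozenges in the orbit space. From \cite{Fe6} we take the plan of passing to limits of such strings, the observation that two strings which link once are linked all along, and the idea of looking for limits which do not link. In \cite{Fe6} these ideas are carried out with surfaces in the universal cover, called walls, and with their convex hulls. We use neither, and argue in the orbit space.

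The basic tool is a finiteness property. The corners of pairwise unlinked strings are locally totally ordered, like the leaves of a geodesic lamination in a surface. Such a lamination has finitely many boundary leaves \cite{CB}, and we prove the analogous fact for corners. This first shows that a chain of lozenges through a singular or branching orbit is finite. It follows that limits of strings avoid all singular and branching leaves, so no degenerate limits have to be classified.

Next we show that linked strings generate further strings. So if the flow is not $\R$-covered, zooming in at the edge of the set of corners produces a string that links with nothing. Finally, the finiteness property shows that the lozenges of the unlinked strings cover every periodic point. But singular points and common corners of adjacent lozenges are never inside a lozenge. Hence there are no limit strings at all.

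\subsection{Description of the sections}

Section \ref{background} collects the known results that we use. Section \ref{monotone} proves the finiteness property. Section \ref{limits} studies limits of strings, and Section \ref{unlinked} studies unlinked strings. The proof of the Main Theorem ends in Section \ref{completion}. Theorems \ref{existence} to \ref{drilled} are proved in Section \ref{applications}, and Section \ref{future} lists two questions.

\section{Background on pseudo-Anosov flows}\label{background}

Until Section \ref{applications}, $\Phi$ is a pseudo-Anosov flow in a closed oriented hyperbolic $3$-manifold $M$, and $\Gamma=\pi_1(M)$. A general reference is \cite{BM}.

The orbit space $\oo$ of the lifted flow $\wwp$ in $\mt$ is a plane \cite{FM}, on which $\Gamma$ acts preserving orientation. It has two transverse singular foliations. We write $s(x)$ and $u(x)$ for the stable and unstable leaves of $x$. A leaf is a properly embedded line, or a union of properly embedded rays issuing from one singular point. A stable and an unstable leaf meet at most once. A leaf is \emph{branching} if it is not separated from some other leaf in its leaf space. A point or a leaf is \emph{periodic} if its stabilizer is nontrivial. \emph{Invariant} means $\Gamma$-invariant. Closed invariant subsets of $\oo$ correspond to compact flow invariant subsets of $M$.

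A \emph{rectangle} is an embedded copy of $(0,1)^2$ or $[0,1]^2$ in which stable leaves are horizontal and unstable leaves are vertical. We use orientation preserving coordinates and name directions by the points of the compass. The compass is defined only up to a half turn, and a choice of it is carried along whichever rectangles, lozenges or arcs are being considered.

A \emph{quadrant} at $x$ is a component of $\oo-(s(x)\cup u(x))$ with $x$ in its closure. It is bounded by a stable ray and an unstable ray. It is \emph{positive} if turning counterclockwise through it leads from the stable ray to the unstable ray, and \emph{negative} otherwise. At a nonsingular point the positive quadrants are the northeast and southwest ones. Reversing the orientation of $M$ exchanges the signs, so every statement about positive objects has a negative version.

\begin{define}
A \emph{lozenge} is an open rectangle $L$ whose closure in $\oo$ is a product foliated copy of $[0,1]^2$ with two opposite vertices deleted. The remaining vertices $x,y$ are its \emph{corners}, and we write $L=L(x,y)$. Two lozenges are \emph{adjacent} if they share a corner and a side.
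\end{define}

A lozenge contains no singular point, although its boundary may. It lies in a quadrant at each corner, and these two quadrants have the same sign, the \emph{sign} of the lozenge. Adjacent lozenges have opposite signs. We use two standard properties constantly.

\begin{itemize}
\item[(L1)] $s(x)\cap u(y)=\emptyset=u(x)\cap s(y)$.
\item[(L2)] Each stable leaf through an open unstable side of $L$ crosses $L$, and so does each unstable leaf through an open stable side. Any two such leaves, one of each kind, meet in $L$.
\end{itemize}

By (L2), a quadrant at $x$ contains at most one lozenge with corner $x$.

A \emph{chain} is a sequence of points $(x_n)$, its corners, such that consecutive points are the corners of a lozenge. It is a \emph{string} if each interior corner is nonsingular and its two lozenges in the chain lie in opposite quadrants. All lozenges of a string have the same sign. Each leaf through an interior corner of a string separates the earlier lozenges from the later ones. With (L1) this gives:

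\begin{itemize}
\item[(L3)] In a string, $s(x_n)\cap u(x_m)=\emptyset$ for $n\ne m$, and a leaf meets at most one of the lozenges.
\end{itemize}

The following results are stated for pseudo-Anosov flows in \cite{Fe2}, where (b), (c), (d) are Theorems 4.8, 4.9 and 4.10. See also \cite{BM}.

\begin{theorem}\label{structure}
\begin{enumerate}
\item[(a)] Stabilizers of points and leaves are cyclic, and a periodic leaf has exactly one periodic point. If $g\ne1$ fixes $p$ and its prongs, then $g$ contracts one leaf of $p$ towards $p$ and expands the other. Singular points are periodic and form finitely many $\Gamma$-orbits.
\item[(b)] Two points fixed by the same $g\neq1$ are joined by a finite chain.
\item[(c)] Branching leaves are periodic and form finitely many $\Gamma$-orbits. The periodic points of two nonseparated leaves are joined by a chain of at least two lozenges in which consecutive lozenges are adjacent.
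\item[(d)] There is no \emph{product region}. That is, there is no nondegenerate stable arc with unstable rays issuing from its points so that all these rays meet the same stable leaves. The same holds with the foliations exchanged.
\end{enumerate}
\end{theorem}

Part (d) uses that $\Phi$ is not a suspension Anosov flow, since $M$ is hyperbolic. We also need two theorems of Fenley.

\begin{theorem}[\cite{Fe5}, Theorem 5.2]\label{corners}
There is $a_0$ so that the two corners of any lozenge, viewed as orbits in $\mt$, are at Hausdorff distance at most $a_0$.
\end{theorem}

\begin{theorem}[\cite{Fe5}, Main Theorem]\label{criterion}
The flow $\Phi$ is quasigeodesic if and only if the number of closed orbits in a free homotopy class is uniformly bounded.
\end{theorem}

The statement in \cite{Fe5} also excludes suspension Anosov flows and nontrivial free homotopies from an orbit to itself. Neither occurs in a hyperbolic manifold.

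By Theorem \ref{structure}(a), a closed invariant set that meets a periodic leaf contains its periodic point. Also, \emph{the translates of any leaf $\ell$ are dense in $\oo$}. Indeed their closure contains each periodic point whose transverse leaf meets $\ell$. Periodic points are dense, so this closure has interior, and by transitivity it is $\oo$.

\subsection{Periodic chains and special points}

\begin{lemma}\label{group}
Suppose that $\Gamma$ acts on a set with cyclic stabilizers. Then an element $g\ne1$ has finitely many fixed points in each $\Gamma$-orbit.
\end{lemma}

\begin{proof}
If $g$ fixes $a$ and $\gamma a$, then $g$ and $\gamma^{-1}g\gamma$ lie in one cyclic group, so they have the same axis in $\mathbb H^3$. Thus $\gamma$ stabilizes the axis of $g$. This stabilizer contains $\langle g\rangle$ with finite index, and $\gamma a$ depends only on $\gamma\langle g\rangle$.
\end{proof}

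Let $p$ be periodic, and let $g\ne1$ fix $p$ and its prongs. If $g$ fixes a corner of a lozenge and the prongs there, then it preserves the lozenge. It therefore fixes the other corner, a quadrant there, and all the prongs there. With Theorem \ref{structure}(b), this shows that three sets coincide: the points joined to $p$ by a chain, the fixed points of $g$, and the points fixed by some nontrivial power of $g$. We call this set $C(p)$. By Lemma \ref{group}, $C(p)$ meets each $\Gamma$-orbit in a finite set.

\begin{define}
A periodic point is \emph{special} if it is singular or is the common corner of two adjacent lozenges.
\end{define}

Special points form finitely many $\Gamma$-orbits. To see this, let $L(q,q')$ and $L(q,q'')$ be adjacent, say along an unstable side, with $q$ periodic. The stable leaves through this side accumulate on both $s(q')$ and $s(q'')$, so these leaves are branching. By Theorem \ref{structure}(c) there are finitely many possibilities for $q'$ up to $\Gamma$, and $q'$ is a corner of finitely many lozenges.

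The same theorem shows that every singular or branching leaf passes through $C(p)$ for some special $p$. In particular special points exist if $\Phi$ is not $\R$-covered.

\subsection{Linking}

Part (a) below is the non-corner criterion of \cite{BFrM}. Part (b) is the orbit space form of the linking used in \cite[Section 7]{Fe6}.

\begin{lemma}\label{link}
Let $z$ be a point of a positive lozenge $L(x,y)$.
\begin{enumerate}
\item[(a)] No negative lozenge has $z$ as a corner. Hence no special point lies in a lozenge.
\item[(b)] If $z$ is a corner of two positive lozenges, then one of them contains $x$ and the other contains $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x$ to the southwest. The west, south, east and north rays of $z$ meet $u(x)$, $s(x)$, $u(y)$ and $s(y)$ respectively. By (L2), a lozenge to the southeast of $z$ would force $s(x)$ to meet $u(y)$, against (L1). The northwest is similar. Part (b) is immediate from (L2).
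\end{proof}

Part (b) can be iterated. Suppose that $(x_n)$ and $(y_n)$ are bi-infinite positive strings, and that a corner of one lies in a lozenge of the other. Then after reindexing
\begin{equation}\label{interlace}
y_n\in L(x_n,x_{n+1})\quad\text{and}\quad x_{n+1}\in L(y_n,y_{n+1})\qquad\text{for all }n.
\end{equation}
In this case the strings are \emph{linked}.

\subsection{The action on arcs}

There is $\epsilon>0$ with the following property. Let $x\neq w$ lie on one stable leaf, and let $\tilde x\in\mt$ be a point of the orbit $x$. The distance from $\wwp_t(\tilde x)$ to the orbit $w$ exceeds $\epsilon$ for all sufficiently negative $t$, and tends to $0$ as $t\to+\infty$. The convergence is uniform when $\tilde x$ and the arc $[x,w]$ vary in compact families. Unstable leaves behave in the same way with time reversed.

An \emph{arc} will mean a nondegenerate compact arc in a leaf, with no singular point on it. The next lemma is a form of the properness and cocompactness discussed in \cite{BFeM}.

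\begin{lemma}\label{arcs}
Let $\sigma_k=[x_k,w_k]$ be a sequence of arcs, all stable or all unstable.
\begin{enumerate}
\item[(a)] If $\gamma_k\in\Gamma$, and both $\sigma_k$ and $\gamma_k\sigma_k$ converge to arcs, then $\gamma_k$ has a constant subsequence.
\item[(b)] If the $x_k$ lie in a closed invariant set without singular points, then there are $\gamma_k\in\Gamma$ so that a subsequence of $\gamma_k\sigma_k$ converges to an arc.
\end{enumerate}
\end{lemma}

\begin{proof}
Say the arcs are stable. For (a), choose convergent lifts $\tilde x_k$ and times $t_k$ so that $\gamma_k\wwp_{t_k}(\tilde x_k)$ converges. If $t_k\to+\infty$ along a subsequence, uniform contraction shrinks $\gamma_k\sigma_k$ to a point. If $t_k\to-\infty$, it shrinks $\sigma_k$ to a point. So $t_k$ is bounded, and we conclude by proper discontinuity in $\mt$.

For (b), choose $\delta<\epsilon$ so that the $2\delta$-ball about any point of $\mt$ over the closed invariant set lies in a nonsingular product box. Some point of the orbit $x_k$ is at distance exactly $\delta$ from the orbit $w_k$. Translate this point into a compact fundamental domain and take a subsequence.
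\end{proof}

\section{Monotone sets}\label{monotone}

\begin{define}
A closed invariant set $Z\subset\oo$ is \emph{monotone} if no open rectangle contains two points of $Z$ with one strictly northeast of the other. A \emph{gap} of $Z$ is a pair $(x,Q)$, where $x\in Z$ is on no singular leaf, $Q$ is a negative quadrant at $x$, and $x$ is isolated in $Z\cap\overline Q$.
\end{define}

In an open rectangle, the points of a monotone set are totally ordered by the relation ``weakly northwest of''.

\begin{proposition}\label{gaps}
The gaps of a monotone set $Z$ form finitely many $\Gamma$-orbits. If $(x,Q)$ is a gap and $x$ is not periodic, then each of the two rays bounding $Q$ contains a point of $Z$ other than $x$.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many open flow boxes of diameter less than $\epsilon$, whose cross sections are open rectangles or standard neighborhoods of a prong singularity. Lift them to $\mt$. The projection to $\oo$ of a nonsingular lifted box is its \emph{tile}. The projection of a singular box is cut by its stable and unstable prongs into finitely many open rectangles, which are its tiles.

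Let $(x,Q)$ be a gap. Divide the orbit $x$ into consecutive segments of a fixed small length, indexed by $n\in\mathbb Z$, and choose a lifted box $B_n$ containing the $n$-th segment. Let $R_n$ be the tile of $B_n$ containing $x$, and put $D_n=R_n\cap R_{n+1}$. The set $D_n$ contains the closed rectangle spanned by any two of its points. Since $B_n$ meets $B_{n+1}$, the quadruples $(B_n,R_n,B_{n+1},R_{n+1})$, taken over all gaps and all $n$, form finitely many $\Gamma$-orbits.

Call $n$ \emph{terminal} if $D_n\cap Z\cap\overline Q=\{x\}$. In that case $x$ is an extreme point of the ordered set $Z\cap D_n$, and $Q$ records at which end it lies. So a given quadruple is terminal for at most two gaps.

Suppose that $n$ is not terminal. Since $Z$ is closed and $(x,Q)$ is a gap, $x$ has an immediate successor $w_n$ in $Z\cap D_n$ in the direction of $Q$. A point of $Z\cap R_n$ or $Z\cap R_{n+1}$ between $x$ and $w_n$ would lie in the rectangle spanned by $x$ and $w_n$, hence in $D_n$. Thus $w_n$ is also the immediate successor of $x$ in $Z\cap R_n$ and in $Z\cap R_{n+1}$. It follows that $w_n=w_{n+1}$ whenever neither index is terminal.

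Suppose now that no $n\ge n_0$ is terminal, and let $w$ be the common value of these $w_n$. The point $v=u(x)\cap s(w)$ lies in every $R_n$ with $n\ge n_0$. So the orbit $v$ passes within $\epsilon$ of the orbit $x$ at arbitrarily late times. They are in one unstable leaf, so $v=x$, that is, $w\in s(x)$. In the same way, if no $n\le n_0$ is terminal then the corresponding successor is in $u(x)$.

If there were no terminal index, we would get $w\in s(x)\cap u(x)=\{x\}$, which is false. So every gap has a terminal index, and the first statement follows.

If a gap $(x,Q)$ has infinitely many terminal indices, they involve infinitely many boxes, because the orbit $x$ is properly embedded. Then some $\gamma\ne1$ carries one of the corresponding quadruples to another and fixes $x$. So for nonperiodic $x$ there are finitely many terminal indices. The successors for $n\to+\infty$ and $n\to-\infty$ are the required points.
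\end{proof}

The following terminology adapts that of Barbot \cite{Ba}. An invariant set $X$ is \emph{simple} if each of its points is a nonsingular corner of two positive lozenges, and none of these lozenges contains a point of $X$. By (L2), the closure of a simple set is monotone. For $\R$-covered flows, the next result should be compared with \cite{BF}.

\begin{corollary}\label{simple}
If $X$ is simple and $p$ is periodic, then $X\cap C(p)$ is finite.
\end{corollary}

\begin{proof}
We may assume that all points of $X$ are periodic. We claim that each $x\in X$ is isolated in $X$. Let $y\in X$ be very near $x$ and distinct from it. Then $y$ is not on a leaf of $x$, since a leaf has only one periodic point. It is not in a positive quadrant at $x$, by monotonicity. Suppose it is in a negative quadrant, and let $g\ne1$ fix $x$ and its prongs. As $g$ expands one direction and contracts the other, one of $y,gy$ is strictly northeast of the other in a rectangle around $x$. This also contradicts monotonicity.

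So every point of $X$ carries a gap of $\overline X$. By Proposition \ref{gaps}, $X$ consists of finitely many $\Gamma$-orbits, and each of them meets $C(p)$ in a finite set.
\end{proof}

\begin{proposition}\label{special}
If $p$ is special then $C(p)$ is finite.
\end{proposition}

\begin{proof}
Suppose not. The graph with vertices $C(p)$ and edges the lozenges is connected and locally finite, so there is an infinite chain with distinct corners starting at $p$. Only finitely many points of $C(p)$ are special. Starting from the last special corner, we get a chain $(x_n)_{n\ge0}$ in which $x_0$ is the only special corner. This chain is a string, and we may assume that it is positive.

We claim that $X=\Gamma\cdot\{x_n:n\ge1\}$ is simple. Otherwise some $L(x_i,x_{i+1})$ contains an interior corner of a translated string $(\gamma x_n)$. By Lemma \ref{link}(b), $x_i$ lies in a lozenge of the translated string. So $x_i$ is not special, and $i\ge1$. By Lemma \ref{link}(b) again, $L(x_{i-1},x_i)$ contains a corner of the translated string. This corner is not special, so it is interior, and we can repeat the argument with $i-1$. This cannot go on forever, which proves the claim.

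Since $X\cap C(p)$ is infinite, this contradicts Corollary \ref{simple}.
\end{proof}

\section{Limits of strings}\label{limits}

Let $\K_N$ be the set of middle corners $x_0$ of positive strings $(x_n)_{|n|\le N}$, and put
$$\K=\bigcap_N\overline{\K_N}.$$
This set is closed and invariant. By compactness of $M$, it is nonempty if there are arbitrarily long positive strings.

Given $x\in\K$, choose positive strings $(x^k_n)_{|n|\le k}$ with $x_0^k\to x$. By Theorem \ref{corners} and a diagonal argument, we may assume that
\begin{equation}\label{diagonal}
x_n^k\to x_n\in\K\quad\text{as }k\to\infty,\qquad\text{for every }n\in\mathbb Z.
\end{equation}
In this section we show that $(x_n)$ is itself a string.

\begin{lemma}\label{compact}
Let $g\ne1$ fix $p$ and its prongs. If $Y\subset\oo$ is compact and $gY=Y$, then $Y\subset C(p)$.
\end{lemma}

\begin{proof}
On a leaf preserved by a power of $g$, every point except the periodic one has unbounded $g$-orbit. So $Y$ meets such a leaf only in $C(p)$.

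Each $q\in Y\cap C(p)$ is isolated in $Y$. Otherwise suitable powers of $g$ would move points of $Y$ near $q$ so that they accumulate on a point of $s(q)\cup u(q)$ other than $q$. Therefore $Y'=Y-C(p)$ is compact and $g$-invariant, and it meets no leaf preserved by a power of $g$. Suppose that $Y'$ is not empty.

Order the stable leaves meeting $Y'$ by declaring $\ell<\ell'$ when $\ell$ separates $p$ from $\ell'$. This partial order is $g$-invariant. Cover $Y'$ by finitely many closed rectangles $R$. For each of them take the highest and the lowest leaf through $Y'\cap R$, and let $E$ be the finite set of leaves so obtained. Any other leaf through $Y'\cap R$ separates the highest from the lowest, so it is smaller than one of them. Hence maximal leaves exist and all lie in $E$. A power of $g$ then preserves one of them, a contradiction.
\end{proof}

\begin{proposition}\label{avoid}
The set $\K$ contains no special point, and it meets no singular or branching leaf.
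\end{proposition}

\begin{proof}
Since $\K$ is closed and invariant, it suffices to show that $\K$ misses $C(p)$ for special $p$. Suppose that $x\in\K\cap C(p)$, and take strings as in \eqref{diagonal}. Let $g\ne1$ fix $p$ and its prongs, so that $gx=x$.

Fix $n$. For each $j$ we have $g^jx_0^k\to x$ as $k\to\infty$. By Theorem \ref{corners}, the orbit $g^jx_n$ meets the closed ball of radius $|n|a_0+1$ about a fixed point of the orbit $x$. So the $g$-orbit of $x_n$ has compact closure in $\oo$, and $x_n\in C(p)$ by Lemma \ref{compact}.

By Proposition \ref{special}, infinitely many $x_n$ equal one point $q$. A neighborhood of $q$ is a union of finitely many closed rectangles. So for large $k$ there are $n\ne m$ with $x_n^k$ and $x_m^k$ in the same closed rectangle. Then $s(x_n^k)$ meets $u(x_m^k)$, contradicting (L3).
\end{proof}

Limits of lozenges in general are analyzed in \cite[Section 3]{Fe6}. By Proposition \ref{avoid} we only need the simplest case.

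\begin{lemma}\label{limitlozenge}
Let $L_k=L(x_k,y_k)$ be positive lozenges with $x_k\to x$ and $y_k\to y$. Suppose that no leaf through $x$ or $y$ is singular or branching. Suppose also that, for fixed compasses near $x$ and $y$, each $L_k$ is northeast of $x_k$ and southwest of $y_k$. Then $x,y$ are the corners of a lozenge which is northeast of $x$ and southwest of $y$.
\end{lemma}

\begin{proof}
Let $I,J$ be the open east and north rays of $x$, and let $I',J'$ be the open west and south rays of $y$. Compact arcs in these leaves have rectangle neighborhoods. So the leaves transverse to a compact part of any of the four rays all cross $L_k$ for large $k$. In particular each unstable leaf through $I$ meets each stable leaf through $J$, and these intersection points form an open rectangle $L$.

We claim that $u(a)$ meets $I'$ for every $a\in I$. Choose $a^-,a^+\in I$ to the west and to the east of $a$. For large $k$, $u(a^+)$ separates $u(a)$ from $y_k$. So $y\notin u(a)$, and $u(a)$ separates $y$ from $u(c)$ for all $c\in[a^-,a)$.

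Suppose that $u(a)$ misses $s(y)$. Then $u(c)$ misses $s(y)$ for all $c\in[a^-,a]$. The leaf $u(c)$ leaves $L_k$ to the north at a point of $s(y_k)$. Since $s(y)$ is not branching, an accumulation point of these exit points would lie in $s(y)$. So the exit points go to infinity, and the segments $u(c)\cap L_k$ exhaust a ray going north from $c$. A stable leaf meeting one of these open rays crosses $L_k$ for large $k$, so it meets all of them. This is a product region, which is impossible.

So $u(a)$ meets $s(y)$ at a point other than $y$. This point is the limit of the exit points of $u(a)$, so it lies in $I'$. This proves the claim.

By symmetry, unstable leaves give a bijection $I\to I'$ and stable leaves give a bijection $J\to J'$. Moving away from $x$ corresponds to moving towards $y$, because this is so in each $L_k$. Hence the product structure of $L$ extends to the four rays and to $x,y$. The resulting set is closed, since it is bounded by the two proper lines $I\cup\{x\}\cup J$ and $I'\cup\{y\}\cup J'$. Thus $L$ is the required lozenge.
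\end{proof}

\begin{corollary}\label{strings}
The set $\K$ is exactly the set of corners of bi-infinite positive strings, and each of its points lies in only one such string. For $x\in\K$ with a compass, let $x^+$ be the other corner of the lozenge northeast of $x$. Then $x^+$ depends continuously on $x\in\K$.
\end{corollary}

\begin{proof}
By Proposition \ref{avoid} and Lemma \ref{limitlozenge}, the sequence $(x_n)$ in \eqref{diagonal} is a positive string through $x$. It is unique because $x$ has only two positive quadrants. Conversely, corners of bi-infinite positive strings lie in every $\K_N$. If $x_k\to x$ in $\K$, then $x_k^+$ is bounded by Theorem \ref{corners}, and each of its accumulation points is $x^+$ by Lemma \ref{limitlozenge}.
\end{proof}

\section{Unlinked strings}\label{unlinked}

A \emph{lozenge of $\K$} is a positive lozenge with corners in $\K$. Let $\X$ be the set of points of $\K$ that lie in no lozenge of $\K$. This set is closed, invariant and simple, hence monotone. By \eqref{interlace} it is a union of strings, namely those that are linked with no string in $\K$. A \emph{lozenge of $\X$} is a lozenge of one of these strings.

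\subsection{Existence}

\begin{lemma}\label{product}
Suppose that $y\in\K$ lies in a lozenge $L$ of $\K$. Then both endpoints of the horizontal segment of $\overline L$ through $y$ belong to $\K$.
\end{lemma}

\begin{proof}
Index the two strings as in \eqref{interlace}, with $y=y_0$, $L=L(x_0,x_1)$, and $x_0$ to the southwest. Put
$$z_n=u(x_n)\cap s(y_n)\ \text{ for $n$ even},\qquad z_n=s(x_n)\cap u(y_n)\ \text{ for $n$ odd}.$$
These points exist by \eqref{interlace}, and are nonsingular by Proposition \ref{avoid}.

Choose coordinates in which the closures of $L(x_0,x_1)$ and $L(y_0,y_1)$ are $[0,2]^2$ and $[1,3]^2$, each without its northwest and southeast vertices. Their union contains the closed set
$$\bigl([0,3]\times[1,2]\bigr)-\{(0,2),(3,1)\}.$$
This is the closure of a lozenge with southwest corner $z_0=(0,1)$ and northeast corner $z_1=(3,2)$. The same picture applies for every $n$, with the foliations exchanged when $n$ is odd. So $(z_n)$ is a bi-infinite positive string, and the west endpoint $z_0$ is in $\K$. A half turn gives the east endpoint.
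\end{proof}

\begin{proposition}\label{nonempty}
If $\K$ is neither empty nor all of $\oo$, then $\X$ is not empty.
\end{proposition}

\begin{proof}
The translates of any leaf are dense, so $\K$ contains no leaf. Hence there is a stable arc $[x,w]$ that meets $\K$ only at $x$. Choose $w_k\in(x,w]$ tending to $x$. By Lemma \ref{arcs}(b) we may assume that $\gamma_k[x,w_k]$ converges to an arc $[x',w']$ for some $\gamma_k\in\Gamma$. Then $x'\in\K$, and $\gamma_k$ has no constant subsequence because $[x,w_k]$ shrinks to a point.

Suppose that $x'$ lies in a lozenge $L$ of $\K$. Then so does $\gamma_kx$ for large $k$. The set $\gamma_k(x,w]$ misses $\K$, so by Lemma \ref{product} it is contained in the horizontal segment of $\overline L$ through $\gamma_kx$. Therefore a subsequence of $\gamma_k[x,w]$ converges to an arc containing $[x',w']$. This contradicts Lemma \ref{arcs}(a). So $x'\in\X$.
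\end{proof}

\subsection{Asymptotic strings}

The set $\X$ contains no periodic point $x$. Otherwise the whole string of $x$ would lie in $\X\cap C(x)$, against Corollary \ref{simple}. Since $\X$ is closed and invariant, it follows that \emph{$\X$ meets no periodic leaf}.

For $x\in\X$ with a compass, we write $x_0=x$ and $x_{n+1}=x_n^+$ for its string. Rays at $x$ are now taken open.

\begin{lemma}\label{asymptotic}
Let $x\in\X$ and $m\ge0$.
\begin{enumerate}
\item[(a)] The map $y\mapsto y_{2m}$ is an order preserving bijection from the points of $\X$ on the north ray of $x$ to those on the north ray of $x_{2m}$. The same holds for the west rays.
\item[(b)] If the northwest quadrant at $x$ is a gap of $\X$, so is the northwest quadrant at $x_{2m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\X$ be on the north ray of $x$. The stable leaves through this ray accumulate on both $s(x^+)$ and $s(y^+)$. These leaves are not branching, so they are equal. The leaf $s(y)$ crosses $L(x,x^+)$ and meets $u(x^+)$. So $u(x^+)$ crosses $L(y,y^+)$, which means that $y^+$ is on the east ray of $x^+$.

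Exchanging the foliations, if $y$ is on the east ray of $x$ then $y^+$ is on the north ray of $x^+$. A half turn gives the converses of both implications. Applying these equivalences to all pairs of points of $\X$ on a leaf proves (a).

For (b), by Proposition \ref{gaps} both the north ray and the west ray of $x$ meet $\X$. By (a) there are $v\in\X$ on the north ray of $x_{2m}$ and $w\in\X$ on its west ray. Let $y\ne x_{2m}$ be a point of the closed northwest quadrant very near $x_{2m}$. If $y\notin u(x_{2m})$, then $v$ is strictly northeast of $y$ in a thin rectangle along $[x_{2m},v]$. If $y\in u(x_{2m})$, then $y$ is strictly northeast of $w$ in a thin rectangle along $[w,x_{2m}]$. In both cases $y\notin\X$, because $\X$ is monotone.
\end{proof}

\subsection{Unlinked strings cover the periodic points}

\begin{proposition}\label{fill}
If $\X$ is not empty, then every periodic point lies in a lozenge of $\X$.
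\end{proposition}

\begin{proof}
Suppose that the periodic point $p$ lies in no lozenge of $\X$. The union of these lozenges is open, invariant and nonempty, so it meets some open prong $\ell$ of $s(p)$. Choose $g$ fixing $p$ and its prongs, and identify $\ell$ with $(0,\infty)$ so that $g(t)=2t$. Let east be the increasing direction along $\ell$.

A lozenge $L$ of $\X$ that meets $\ell$ does so in an interval $I(L)=(a,b)$. Its southwest corner is on $u(a)$ to the south of $\ell$, and its northeast corner is on $u(b)$ to the north of $\ell$. We have $0<a<b<\infty$, since $\X$ misses $u(p)$. We will use the following comparison.

\begin{itemize}
\item[$(*)$] If $I(L)$ and $I(L')$ have the same west endpoint, and the southwest corner of $L'$ is strictly nearer to $\ell$ than that of $L$, then $I(L')\supsetneq I(L)$. The same holds for east endpoints and northeast corners.
\end{itemize}

Indeed, the south side of $L'$ then crosses $L$ and meets its east side. So the leaf containing this east side crosses $L'$.

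\step{Claim 1.} \emph{Any two of the intervals $I(L)$ are nested or disjoint.}

Suppose that $I(L)=(a,b)$ and $I(L')=(a',b')$ with $a<a'<b<b'$. Let $x,x'$ be the southwest corners. The leaf $u(x')$ crosses $L$, and $x'\notin L$ because $\X$ is simple. So, going south from $a'$, this leaf meets $s(x)$ at or before $x'$. Thus $s(x)$ meets the closed west side of $L'$, and so it meets every unstable leaf that crosses $L'$. One of these is $u(b)=u(x^+)$. This contradicts (L1).

\step{Claim 2.} \emph{Some interval $I(L)$ is maximal for inclusion.}

If $(a,b)$ is one of the intervals then so is $(2a,2b)$, and Claim 1 gives $b\le2a$. So the intervals containing a given one are nested, and their union $(a_\infty,b_\infty)$ has compact closure in $\ell$. Choose lozenges $L_k$ of $\X$ with $I(L_k)=(a_k,b_k)$ increasing to this union, and let $z_k$ be their southwest corners.

By Lemma \ref{arcs}(b) we may assume that the unstable arcs $\gamma_k[z_k,a_k]$ converge to an arc $[z',a']$, with $z'\in\X$. Let $L'$ be the lozenge of $\X$ with corner $z'$ and with this arc in a side. By Corollary \ref{strings}, the other corners of $\gamma_kL_k$ converge to the other corner of $L'$. Hence $\gamma_k[a_k,b_k]$ converges to the horizontal arc of $\overline{L'}$ through $a'$. By Lemma \ref{arcs}(a), $\gamma_k$ equals a fixed $\gamma$ along a subsequence. Then $I(\gamma^{-1}L')=(a_\infty,b_\infty)$, which proves the claim.

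\medskip
Call $L$ \emph{outermost} if $I(L)$ is maximal.

\step{Claim 3.} \emph{If $L$ is outermost with southwest corner $x$, then the northwest quadrant at $x$ is a gap of $\X$.}

Let $I(L)=(a,b)$. Suppose that $y\in\X-\{x\}$ is in the closed northwest quadrant and very near $x$. The north ray of $y$ meets $\ell$ at a point $a'\le a$, so $L(y,y^+)$ meets $\ell$ in an interval $(a',b')$. The east ray of $y$ meets every unstable leaf that crosses $L$, so $b'\ge b$. By maximality $a'=a$ and $b'=b$. Then $y$ is on the north ray of $x$, and $(*)$ gives a contradiction.

\step{Claim 4.} \emph{With $L,x,a$ as in Claim 3, there is a first point $y$ of $\X$ on the north ray of $x$. The lozenge $L'$ southwest of $y$ is outermost, and $I(L')$ has east endpoint $a$.}

The point $y$ exists by Claim 3, Proposition \ref{gaps} and the fact that $\X$ is closed. It is not on the periodic leaf $s(p)$. It is not south of $\ell$, by $(*)$ and the maximality of $I(L)$. So the east side of $L'$ passes through $a$, and $I(L')=(a',a)$ for some $a'$.

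Suppose that $I(L'')\supsetneq I(L')$. By Claim 1 and maximality, $I(L'')$ is disjoint from $I(L)$, so its east endpoint is $a$. The northeast corner of $L''$ is then on the north ray of $x$, and by $(*)$ it comes before $y$. This contradicts the choice of $y$.

\step{End of the proof of Proposition \ref{fill}.}
By Claims 2 and 4 there are outermost lozenges $L_0,L_1,L_2,\dots$ whose intervals follow one another westwards along $\ell$. Let $W_j=(x^j_n)_{n\in\mathbb Z}$ be the string of $L_j$, indexed so that $L_j$ has southwest corner $x^j_0$ and northeast corner $x^j_1$. The strings $W_j$ are distinct by (L3). By Claim 3 and Proposition \ref{gaps}, they lie in finitely many $\Gamma$-orbits.

By Lemma \ref{asymptotic}(b), the northwest quadrants at the points $x^0_{2n}$, $n\ge0$, are all gaps. Two of these gaps are in the same $\Gamma$-orbit. So there are $h\in\Gamma$ and $m>0$ such that $h$ respects the compass along $W_0$ and $hx^0_n=x^0_{n+2m}$ for all $n$.

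Suppose that $h$ shifts $W_j$ by $2m$ in this way. The first point of $\X$ north of $x^j_0$ is $x^{j+1}_1$. By Lemma \ref{asymptotic}(a), the first point of $\X$ north of $x^j_{2m}$ is $x^{j+1}_{1+2m}$. Hence $hx^{j+1}_1=x^{j+1}_{1+2m}$, respecting the compass, so $h$ also shifts $W_{j+1}$ by $2m$. By induction $h\ne1$ preserves every $W_j$.

The stabilizer of a string in $\X$ acts on its corners by isometries of $\mathbb Z$. The action is faithful, because no corner is periodic. As $\Gamma$ is torsion free, the stabilizer is cyclic. By Lemma \ref{group}, $h$ preserves only finitely many strings in each $\Gamma$-orbit. This contradiction proves the proposition.
\end{proof}

\section{Completion of the proof of the Main Theorem}\label{completion}

\begin{proof}[Proof of Theorem \ref{bound}]
The assertion about $\pi_1(M)$ follows from the same assertion in the orientation cover, by squaring elements. So assume that $M$ is oriented. Since $\Phi$ is not $\R$-covered, there is a special point $p$. By Proposition \ref{avoid}, $\K\ne\oo$. If $\K$ were nonempty, then $\X$ would be nonempty by Proposition \ref{nonempty}, and $p$ would lie in a lozenge by Proposition \ref{fill}. This is impossible by Lemma \ref{link}(a).

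So $\K$ is empty, and positive strings have bounded length. Reversing the orientation gives the same for negative strings.

Now let $q$ be any periodic point. If $C(q)$ contains a special point, then it is finite by Proposition \ref{special}, and up to $\Gamma$ there are finitely many such sets. Otherwise each point of $C(q)$ is a nonsingular corner of at most two lozenges, and if there are two they lie in opposite quadrants. Then $C(q)$ is the set of corners of a string. In both cases the size of $C(q)$ is bounded independently of $q$.

The fixed points of a nontrivial element lie in a single set $C(q)$. Finally, freely homotopic closed orbits have lifts that are preserved by a common nontrivial element.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If $\Phi$ is not $\R$-covered, it is quasigeodesic by Theorems \ref{bound} and \ref{criterion}. If $\Phi$ is $\R$-covered, it is not quasigeodesic by \cite{Fe1}.
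\end{proof}

\section{Applications}\label{applications}

\subsection{Existence of quasigeodesic flows}

\begin{proof}[Proof of Theorem \ref{existence}]
If the given flow is not $\R$-covered, it is quasigeodesic. Otherwise it is Anosov. By \cite[Theorem 1.1]{Fe6}, a closed hyperbolic manifold with an Anosov flow has a quasigeodesic pseudo-Anosov flow, possibly after passing to a double cover.
\end{proof}

\subsection{Continuous extension and Peano curves}

A foliation has the \emph{continuous extension property} if the inclusion of each lifted leaf in $\mathbb H^3$ extends continuously to its circle at infinity. It is \emph{almost transverse} to $\Phi$ if it becomes transverse after a dynamic blow up of singular orbits.

\begin{proof}[Proof of Theorem \ref{extension}]
By the Main Theorem, $\Phi$ is quasigeodesic. Fenley \cite{Fe3} proved the continuous extension property for every foliation almost transverse to a quasigeodesic pseudo-Anosov flow; see also \cite{FLT}. For such a flow, \cite[Corollary I]{Fe5} provides an equivariant Peano curve from the ideal circle of $\oo$ onto the sphere at infinity.
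\end{proof}

\subsection{Complements of closed orbits}

\begin{proof}[Proof of Theorem \ref{drilled}]
On each boundary torus of $V$, the stable leaves of the removed orbit trace out a multicurve. Choose on each torus a slope that meets this multicurve essentially in at least three points. There are infinitely many such slopes, so by Thurston's Dehn filling theorem \cite{Th} we can choose them so that the filled manifold $M'$ is hyperbolic.

Fried's surgery \cite{Fr} (see also \cite{BM}) collapses circles of these slopes transverse to the flow. It gives a pseudo-Anosov flow $\Phi'$ in $M'$ and a continuous map $V\to M'$ which, after a time change, takes the flow in $V$ to $\Phi'$. The number of prongs of each core orbit is the chosen intersection number, so $\Phi'$ is singular. By the Main Theorem it is quasigeodesic, and by \cite{Cal} the constants are uniform.

Since $V$ is compact, the lift $f:\widetilde V\to\widetilde{M'}$ of this map is coarsely Lipschitz. If $x,y\in\widetilde V$ bound an orbit segment of duration $T$, then
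$$T\le c\,d(f(x),f(y))+c\le c'\,d(x,y)+c'$$
for uniform constants $c,c'$. Duration and length are comparable by compactness, and the theorem follows.
\end{proof}

\section{Future questions}\label{future}

A) Our argument uses hyperbolicity through transitivity, Lemma \ref{group} and Theorem \ref{criterion}. Proposition \ref{gaps} needs none of these. Can it be used to decide when a flow is quasigeodesic in an atoroidal piece of a toroidal manifold, as asked in \cite{Fe6}? Theorem \ref{drilled} does not cover this case.

\medskip
B) The bound in Theorem \ref{bound} comes from a compactness argument. Can it be estimated from a Markov partition or a Birkhoff section of the flow?

\end{document}
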